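\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\wid}{\operatorname{wd}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\core}{\operatorname{Core}}
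\newcommand{\Cross}{\textup{Cross}}

\title{The critical level of planar Gaussian percolation\\ without symmetry or positivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f$ be a continuous, stationary, centered Gaussian field on $\R^2$ with covariance $\kappa$. We prove that if $\kappa(x)=o(1/\log\log|x|)$, then $\{f\geq-\ell\}$ has a unique unbounded component for $\ell>0$ and none for $\ell<0$. No symmetry, positivity or smoothness is assumed. The same conclusion holds for every ergodic isotropic field, with no rate of decay. In general some rate is needed: we construct a smooth field, with the symmetries of the square and with $\kappa\to0$, which percolates at no level. This answers a question of Muirhead, Rivera and Vanneuville. We also obtain exponential bounds on crossing probabilities under fast decay alone. The proof combines a Talagrand type inequality for averages over translations with an argument on convex hulls of paths, which replaces Russo-Seymour-Welsh theory.
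\end{abstract}

\begin{small}
\tableofcontents
\end{small}

\section{Introduction}

\subsection{Earlier work on planar Gaussian percolation and what is added here}

Let $f$ be a stationary centered Gaussian field on $\R^2$ and let $\calD_\ell=\{f\geq-\ell\}$. Since $f$ and $-f$ have the same law, the level $\ell=0$ is self-dual, and one expects it to be critical for the percolation of $\calD_\ell$. The existing proofs of this fact use hypotheses of four kinds:
\begin{itemize}
\item (Smoothness) The field is differentiable and some of its jets are non-degenerate.
\item (Symmetry) Its law is invariant under the group $D_4$ of symmetries of the square, or under all rotations.
\item (Positivity) Its covariance is non-negative, which gives the FKG inequality.
\item (Decay) Its covariance tends to zero at a prescribed rate.
\end{itemize}
Under positivity, Alexander \cite{al} showed that level lines are bounded, and Beffara and Gayet \cite{bg} proved Russo-Seymour-Welsh (RSW) estimates. The critical level was identified for the Bargmann-Fock field in \cite{rv}, and for a class of white noise convolutions $q*W$ with $q\geq0$ in \cite{mv}. Rivera \cite{ri} weakened $q\geq 0$ to $q*q\geq0$ by applying Talagrand's inequality to a percolation threshold. Muirhead, Rivera and Vanneuville \cite{mrv} then removed positivity for $\ell\neq0$. To our knowledge their result, Theorem \ref{t:mrv} below, is the most general one so far. To obtain percolation at $\ell>0$ it requires smoothness, isotropy and a rate of decay (for fast decay, $D_4$ symmetry is enough).

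In \cite[Section 1.5]{mrv} it is asked whether the rate can be dropped for $D_4$-symmetric fields, whether symmetry can be dropped, whether ergodicity suffices, and whether H\"older fields can be treated. Whether qualitative mixing forces a finite critical level is also raised in \cite{mu}. We show that smoothness is not needed, and that one may drop either the symmetry or, for isotropic fields, the rate (Theorem \ref{t:main}). One may not drop the rate under $D_4$ symmetry: the critical level can then be infinite (Theorem \ref{t:counter}).

Several of our tools come from earlier work. Concentration of thresholds by hypercontractivity is the method of \cite{ri,mrv}, after Talagrand \cite{ta} and Chatterjee \cite{ch}. Replacing FKG by a small change of level is due to \cite{mrv}. Averaging over translations to make influences small is due to Benjamini, Kalai and Schramm \cite{bks}. The idea that paths which cannot be glued must be impossibly convoluted goes back to Bollob\'as and Riordan \cite{br}, who also studied self-dual lattice models with only central symmetry \cite{br2}. We use no RSW estimate. Instead we show that long paths in $\{f>t\}$, $t>0$, must have convex hulls of a very rigid form, and that this rigidity is contradictory.

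\subsection{Setting, notation and statement of the main results}

Throughout, $f$ is an a.s.\ continuous, stationary, centered Gaussian field on $\R^2$, with covariance $\kappa(x)=\E[f(0)f(x)]$ normalized so that $\kappa(0)\leq1$. We write $B(r)$ for the closed disc of radius $r$ centered at $0$. The letters $c,C$ denote positive constants which may change from line to line.

\begin{condition}[Decay]\label{c:decay}
As $|x|\to\infty$:
\begin{itemize}
\item (Weak) $\kappa(x)\log\log|x|\to0$.
\item (Intermediate) $\kappa(x)\log|x|\to0$.
\item (Strong) $\kappa(x)=O(|x|^{-\beta})$ for some $\beta>2$.
\end{itemize}
\end{condition}

\begin{condition}[Isotropy]\label{c:iso}
The function $\kappa$ is radial and tends to $0$ at infinity.
\end{condition}

An isotropic field satisfies Condition \ref{c:iso} exactly when its spectral measure has no atom at $0$, that is, when it is ergodic. Let $\Cross_\ell(R)$ be the event that $\calD_\ell\cap([0,6R]\times[0,4R])$ contains a path from the left side to the right side. We first recall the two closest results.

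\begin{theorem}[\cite{ri}]\label{t:ri}
Let $f=q*W$, where $q\neq0$ is $C^2$ and $D_4$-symmetric, $q*q\geq0$, and $|q(x)|+|\nabla q(x)|=O(|x|^{-\beta})$ with $\beta>2$. Then a.s.\ $\calD_\ell$ has a unique unbounded component if $\ell>0$ and none if $\ell\leq0$. For $\ell>0$ there is $c>0$ with $\P[\Cross_\ell(R)]\geq1-e^{-cR}$ for all $R>0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1.3]{mrv}}]\label{t:mrv}
Assume that $f$ is $C^3$, that $(f(0),f(x),\nabla f(0),\nabla f(x))$ is non-degenerate for $x\neq0$, and that $\kappa\to0$. If $f$ is $D_4$-symmetric and $\ell<0$, then a.s.\ $\calD_\ell$ has no unbounded component. If $f$ is isotropic, $\kappa(x)(\log\log|x|)^{2+\delta}\to0$ for some $\delta>0$, and $\ell>0$, then a.s.\ $\calD_\ell$ has a unique unbounded component.
\end{theorem}

Our results are the following.

\begin{theorem}[The phase transition]\label{t:main}
Assume either (Weak) Condition \ref{c:decay} or Condition \ref{c:iso}. Then, with probability one,
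\begin{itemize}
\item for every $\ell>0$, the set $\calD_\ell$ has exactly one unbounded component;
\item for every $\ell<0$, all components of $\calD_\ell$ are bounded.
\end{itemize}
\end{theorem}

\begin{theorem}[Crossing probabilities]\label{t:cross}
Let $\ell>0$. Under (Intermediate) Condition \ref{c:decay}, $\P[\Cross_\ell(R)]\to1$ as $R\to\infty$. Under (Strong) Condition \ref{c:decay}, there is $c>0$ such that $\P[\Cross_\ell(R)]\geq1-e^{-cR}$ for all $R>0$.
\end{theorem}

\begin{theorem}[A rate is necessary]\label{t:counter}
Let $\omega:\R_+\to[1,\infty)$ tend to infinity. There is a $C^\infty$, $D_4$-symmetric, stationary centered Gaussian field $f\neq0$ with a spectral density, such that
\[
|\kappa(x)|\leq\frac{\omega(|x|)}{\log\log\log|x|}\qquad\text{for }|x|\geq100,
\]
and such that a.s., for every $\ell\in\R$, all components of $\calD_\ell$ are bounded.
\end{theorem}

The fields of Theorem \ref{t:ri} satisfy (Strong) Condition \ref{c:decay}. So for $\ell\neq0$ we recover that theorem with its positivity, symmetry and differentiability hypotheses deleted. A non-zero field with a spectral density has non-degenerate jets at distinct points. Hence, for slowly growing $\omega$, the field of Theorem \ref{t:counter} satisfies the standing assumptions of Theorem \ref{t:mrv}.

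\begin{remark}[What is not proved]
We say nothing about $\ell=0$, where absence of percolation without positivity is a conjecture of \cite{mrv}. For anisotropic fields, we do not locate the optimal rate between $1/\log\log|x|$ and $1/\log\log\log|x|$. The first half of Theorem \ref{t:mrv} needs no rate, so it is not contained in Theorem \ref{t:main}.
\end{remark}

Write $K(\gamma)$ for the convex hull of a path $\gamma$, and $|K(\gamma)|$ for its area. Both halves of Theorem \ref{t:main} come from the following statement.

\begin{proposition}\label{p:hull}
Under the hypotheses of Theorem \ref{t:main}, for every $t>0$, a.s.,
\[
\sup\big\{|K(\gamma)|\ :\ \gamma\text{ is a path in }\{f>t\}\text{ and }0\in K(\gamma)\big\}<\infty\,.
\]
\end{proposition}

In Section \ref{s:key} we state the key estimate, Theorem \ref{t:key}, and prove it from a series of lemmas. These lemmas are proved in Section \ref{s:lemmas}. Section \ref{s:perco} deduces Proposition \ref{p:hull} and Theorems \ref{t:main} and \ref{t:cross}. Section \ref{s:counter}, which is independent of the others, proves Theorem \ref{t:counter}. The classical results we use are listed in Appendix \ref{s:app}.

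\section{The key estimate: Theorem \ref{t:key}}\label{s:key}

In Sections \ref{s:key} and \ref{s:lemmas} we assume either (Weak) Condition \ref{c:decay}, called the \emph{decay case}, or Condition \ref{c:iso}, called the \emph{isotropic case}.

\subsection{Paths and rectangles}\label{ss:paths}

A path is a continuous map from a compact interval, possibly a point, to $\R^2$. A subpath is its restriction to a subinterval. For $u\in S^1$ let
\[
h_\gamma(u)=\max_{x\in\gamma}\langle x,u\rangle,\qquad w_\gamma(u)=h_\gamma(u)+h_\gamma(-u),\qquad \wid\gamma=\min_u w_\gamma(u)\,.
\]
We use the notation $h$ and $w$ for other compact sets too. The hull $K(\gamma)$ lies in a rectangle with sides $\diam\gamma$ and $\wid\gamma$, and
\begin{equation}\label{e:area}
\tfrac12\diam\gamma\cdot\wid\gamma\leq|K(\gamma)|\leq\diam\gamma\cdot\wid\gamma\,.
\end{equation}

For integers $n$ and $j\geq0$, and $\theta\in\R/\pi\Z$, let $Q(n,j,\theta)$ be the image of $[-1,1]^2$ under the linear map $L=r_\theta\circ\operatorname{diag}(2^n,2^{n-j})$, where $r_\theta$ is the rotation of angle $\theta$. To work \emph{in the coordinates of} $Q$ means to apply $L^{-1}$. A path contained in $Q=Q(n,j,\theta)$ \textbf{spans} $Q$ if its diameter is at least $2^{n-3}$. It \textbf{fills} $Q$ if $|K(\gamma)|\geq2^{-9}|Q|$.

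We attach a rectangle to each path near the origin. Let $r\geq0$, and let $\gamma$ satisfy $K(\gamma)\cap B(r)\neq\emptyset$, $\diam\gamma\geq r$ and $\wid\gamma+r>0$. Define the \emph{scale} $n$ of $\gamma$ and $j\geq0$ by
\[
2^{n-2}<\diam\gamma+r\leq2^{n-1},\qquad 2^{n-j-2}<\wid\gamma+r\leq2^{n-j-1}\,.
\]
Take the direction of a strip of width $\wid\gamma$ containing $\gamma$, and let $\theta_i$ be a nearest point to it in $\Theta_i=\pi2^{-i-5}\Z/\pi\Z$. Set $Q_r(\gamma)=Q(n,j,\theta_j)$. Points of $\gamma$ have norm at most $2^{n-1}$, so, using \eqref{e:area},
\begin{equation}\label{e:fits}
\gamma\text{ spans }Q(n,i,\theta_i)\text{ for all }i\leq j,\quad\text{and $\gamma$ fills $Q_r(\gamma)$ if }\wid\gamma\geq r\,.
\end{equation}

\subsection{Paths do not fill large rectangles}

In the isotropic case we discard the frequencies below $2^{-n}$ when working at scale $n$. The next lemma lets us treat both cases together.

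\begin{lemma}\label{l:approx}
There are continuous, stationary, centered Gaussian fields $f_n$, defined on the same space as $f$ and with covariances $\kappa_n$, $\kappa_n(0)\leq1$, and there are integers $k_n\to\infty$, such that:
\begin{enumerate}
\item For every $A>0$, a.s.\ $\sup_{B(A2^n)}|f-f_n|\to0$.
\item $k_n\sup\{|\kappa_n(x)|:|x|\geq2^ne^{-k_n^4}\}\to0$.
\item In the decay case, $f_n=f$ and $k_n=\lceil3\log n\rceil$. In the isotropic case, $f_n$ is isotropic and $\sum_ne^{-k_n}<\infty$.
\end{enumerate}
\end{lemma}

Set $\delta_n=e^{-k_n}$. Let $J_n=3n$ in the decay case. In the isotropic case let $J_n$ be a large absolute constant, fixed in the proof of Lemma \ref{l:directions}. In both cases
\begin{equation}\label{e:sum}
\sum_nJ_n\delta_n<\infty\,.
\end{equation}
Below, ``for large $n$'' means for $n\geq n_0$, where $n_0$ depends only on the law of $f$ and on the parameters $t,\eps,p$.

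\begin{theorem}\label{t:key}
Let $t>0$ and $p\geq1$. For large $n$, and all $j\geq 0$ and $\theta$,
\[
\P\big[\{f_n>t\}\text{ contains a path which fills }Q(n,j,\theta)\big]\leq\delta_n^p\,.
\]
\end{theorem}

\subsection{A Talagrand type inequality for averages over translations}

A \textbf{threshold functional} is a non-decreasing map $F:C^0(\R^2)\to\R$ which depends only on the restriction to some compact set and satisfies $F(u+a)=F(u)+a$ for constants $a$. It is $1$-Lipschitz for the uniform norm. The main example is
\[
T_\calG(u)=\sup_{\gamma\in\calG}\min_\gamma u\,,
\]
where $\calG$ is a non-empty family of paths in a bounded region. Note that $T_\calG(u)>t$ if and only if $\{u>t\}$ contains a member of $\calG$.

\begin{proposition}\label{p:tal}
Let $g$ be a continuous, stationary, centered Gaussian field of variance at most $1$. Assume that its covariance is at most $\eta\in(0,1)$ in absolute value at distances at least $s$. Let $x_1,\dots,x_N$ be at mutual distances at least $2s$, let $F$ be a threshold functional, and let $\bar F=\frac1N\sum_iF(g(\cdot+x_i))$. Then for all $\eps>0$,
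\[
\P\big[|\bar F-\E F(g)|>\eps\big]\leq2e^{-\eps^2/(38\eta)}+\eta^{-1}N^{-\eta/2}\,.
\]
\end{proposition}

Say that $\calG$ is \textbf{$(t,p)$-frequent} (at scale $n$) if $\P[T_\calG(f_n)>t]>\delta_n^p$. This property is preserved by translations. It is also preserved by $x\mapsto-x$, because covariances are even. We write $\calG+[-v,v]$ for the family of all $\gamma+\lambda v$ with $\gamma\in\calG$ and $|\lambda|\leq1$.

\begin{lemma}\label{l:transfer}
Let $\eps>0$ and $p\geq1$. For large $n$, if $\calG$ is $(t,p)$-frequent and $|v|\geq\delta_n^p2^n$, then
\[
\P\big[T_{\calG+[-v,v]}(f_n)>t-\eps\big]\geq1-\delta_n^p\,.
\]
\end{lemma}

\subsection{Directions and shapes of long paths}

Lemma \ref{l:transfer} applies to $f_n$ and to $-f_n$. So two families which are frequent at a positive level cannot be placed in such a way that they must intersect. This has two consequences. The first is that few rectangles matter at each scale.

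\begin{lemma}\label{l:directions}
Let $t>0$ and $p\geq1$. The following hold for large $n$.
\begin{enumerate}
\item If $j\geq10$ and the paths spanning $Q(n,j,\theta)$ form a $(t,p)$-frequent family, then with probability at least $3/4$ the set $\{f_n>t/2\}$ contains a lengthwise crossing of $r_\theta([-2^{n-7},2^{n-7}]\times[-2^{n-j},2^{n-j}])$.
\item There is a deterministic set $\calQ_n$ of at most $CJ_n$ rectangles $Q(n,j,\theta)$, all with $j\leq J_n$, with the following property. Outside an event of probability at most $CJ_n\delta_n^p$, for every $r\geq0$, every path $\gamma\subset\{f_n>t\}$ of scale $n$ with $|Q_r(\gamma)|\geq1$ satisfies $Q_r(\gamma)\in\calQ_n$.
\end{enumerate}
\end{lemma}

The second is that the hull of a path is essentially determined by its perimeter. Define the perimeter, the Steiner point and the centered support function of $K(\alpha)$ by
\[
\per\alpha=\int_{S^1}h_\alpha(u)\,du,\qquad z(\alpha)=\frac1\pi\int_{S^1}h_\alpha(u)\,u\,du,\qquad\tilde h_\alpha(u)=h_\alpha(u)-\langle z(\alpha),u\rangle\,.
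\]

\begin{definition}
A set $U$ is \textbf{$\eta$-rigid} in $Q$ if, in the coordinates of $Q$, any two paths $\alpha,\beta\subset U\cap Q$ with $\per\alpha=\per\beta$ satisfy $|\tilde h_\alpha(u)-\tilde h_\beta(\pm u)|\leq\eta$ for all $u\in S^1$ and both signs.
\end{definition}

\begin{lemma}\label{l:rigid}
Let $t>0$ and $p\geq1$. For large $n$ and all $j,\theta$, the set $\{f_n>t\}$ is $\delta_n^p$-rigid in $Q(n,j,\theta)$ with probability at least $1-\delta_n^p$.
\end{lemma}

\subsection{Descent along subpaths}

For a path with $|K(\gamma)|>0$, define the \textbf{depth} of the origin by $d(\gamma)=\min_uh_\gamma(u)/w_\gamma(u)$. It is invariant under invertible linear maps, it is at most $1/2$, and it is non-negative exactly when $0\in K(\gamma)$. The next lemma is deterministic.

\begin{lemma}\label{l:descent}
There are absolute constants $\eta_0,C>0$ with the following property. Let $U$ be $\eta$-rigid in $Q$ with $0<\eta\leq\eta_0$, and let $\gamma\subset U$ fill $Q$, with $d(\gamma)\geq0$. Then $\gamma$ has a subpath $\gamma'$ with
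\[
\tfrac13|K(\gamma)|\leq|K(\gamma')|\leq\tfrac12|K(\gamma)|\qquad\text{and}\qquad d(\gamma')\geq d(\gamma)-C\eta^{1/4}\,.
\]
\end{lemma}

Iterating it through all scales shows that a path must pass within bounded distance of the origin whenever the origin is deep in its hull.

\begin{lemma}\label{l:near}
Let $t>0$ and $\lambda>0$. A.s.\ there is $\rho<\infty$ such that every path $\gamma\subset\{f>t\}$ with $d(\gamma)\geq\lambda$ meets $B(\rho)$.
\end{lemma}

\subsection{Proof of Theorem \ref{t:key}}

We use Lemma \ref{l:near} to glue together translates of a filling path. Gluing horizontal translates and gluing vertical translates gives two paths whose shapes violate rigidity.

\begin{proof}[Proof of Theorem \ref{t:key}]
Let $c_1\in(0,1]$ be such that every convex subset of $[-1,1]^2$ of area at least $2^{-7}$ contains a disc of radius $c_1$. By Lemma \ref{l:near} there is a deterministic $\rho$ such that, with probability at least $0.9$,
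\begin{itemize}
\item[(A)] every path in $\{f>3t/4\}$ of depth at least $c_1/9$ meets $B(\rho)$.
\end{itemize}
By uniform continuity of $f$ on $B(\rho)$ and the pigeonhole principle, there is $M$ such that, with probability at least $0.9$,
\begin{itemize}
\item[(B)] among any $M$ points of $B(\rho)\cap\{f>3t/4\}$, two are joined by a segment in $\{f>t/2\}$.
\end{itemize}
Let $\xi=c_1/(100M)$. None of these constants depends on $n$.

Suppose that the bound fails for $Q=Q(n,j,\theta)$ with $n$ large, and work in the coordinates of $Q$. Convex subsets of $[-1,1]^2$ are totally bounded for the Hausdorff distance. So there is a convex set $K\subset[-1,1]^2$ of area at least $2^{-7}$ such that the paths whose hull is within $\xi$ of $K$ form a $(t,p+1)$-frequent family. Translate $K$ so that it contains the disc of radius $c_1$ centered at $0$. For $i\in\{1,2\}$ and $1\leq m\leq M$, let $x_{i,m}=50\xi m\,e_i$, so that $|x_{i,m}|\leq c_1/2$.

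Apply Lemma \ref{l:transfer} to the $2M$ translated families, with $\eps=t/8$ and with $v$ the vector whose coordinates are $\xi e_1$. Together with Lemma \ref{l:approx}, this shows that with probability tending to one,
\begin{itemize}
\item[(C)] for all $i,m$ there is a path $\gamma_{i,m}\subset\{f>3t/4\}$ whose hull is within $2\xi$ of $K+x_{i,m}$.
\end{itemize}
By Lemmas \ref{l:rigid} and \ref{l:approx}, also with probability tending to one,
\begin{itemize}
\item[(D)] the set $\{f>t/2\}$ is $\xi$-rigid in $4Q=Q(n+2,j,\theta)$.
\end{itemize}
So there is a realization for which (A)--(D) all hold.

Each $\gamma_{i,m}$ lies in $[-3,3]^2$ and has $h\geq c_1/3$ and $w\leq3$. By (A) it meets $B(\rho)$ (this disc being taken in the original coordinates). By (B), for each $i$ there are $m\neq m'$ such that $\gamma_{i,m}$ and $\gamma_{i,m'}$ are joined by a segment in $\{f>t/2\}$. The union of the two paths and the segment is the image of a path $\alpha_i$. The segment does not enlarge the convex hull, so $K(\alpha_i)$ is within $2\xi$ of $K+[x_{i,m},x_{i,m'}]$.

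Say $\per\alpha_1\leq\per\alpha_2$; the other case is symmetric. Choose a subpath $\beta$ of $\alpha_2$ with $\per\beta=\per\alpha_1$. In the coordinates of $Q$, (D) gives $w_{\alpha_1}(e_1)\leq w_\beta(e_1)+8\xi$. Hence
\[
w_K(e_1)+46\xi\leq w_{\alpha_1}(e_1)\leq w_{\alpha_2}(e_1)+8\xi\leq w_K(e_1)+12\xi\,,
\]
a contradiction.
\end{proof}

\section{Proofs of the lemmas of Section \ref{s:key}}\label{s:lemmas}

\subsection{Proofs of Lemma \ref{l:approx}, Proposition \ref{p:tal} and Lemma \ref{l:transfer}}

\begin{proof}[Proof of Lemma \ref{l:approx}]
In the decay case, $2^ne^{-k_n^4}\geq2^{n/2}$ for large $n$, and the lemma follows.

In the isotropic case, let $\varrho$ be the spectral measure. Let $g_n$ be the part of the spectral representation of $f$ carried by $\{|\zeta|\leq2^{-n}\}$, and let $f_n=f-g_n$. The field $g_n$ is smooth. The sequence $g_n(0)$ has independent increments and its variance tends to $\varrho(\{0\})=0$, so $g_n(0)\to0$ a.s. Sobolev's inequality for $\nabla g_n$ at scale $2^n$ gives
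\[
\E\Big[\sup_{B(A2^n)}|g_n-g_n(0)|^2\Big]\leq C_A\int_{|\zeta|\leq2^{-n}}4^n|\zeta|^2\,d\varrho(\zeta)\,.
\]
The right side is summable in $n$. This proves the first item.

Let $k_n$ be the largest $k\in\{1,\dots,n\}$ such that
\[
\varrho\big(2^{-n}<|\zeta|\leq2^{3k^4-n}\big)\leq k^{-2}\,.
\]
The value $k=1$ is always allowed. For fixed $k$, each $\zeta$ belongs to at most $3k^4$ of these annuli, so the inequality fails for at most $3k^6$ values of $n$. Thus $\#\{n:k_n<k\}\leq k+3k^6$. It follows that $k_n\to\infty$ and $\sum e^{-k_n}<\infty$.

Finally, $\kappa_n(x)=\int_{|\zeta|>2^{-n}}\mathcal J(|\zeta||x|)\,d\varrho(\zeta)$, where $\mathcal J$ is the Bessel function of order zero and $|\mathcal J(r)|\leq\min(1,r^{-1/2})$. For $|x|\geq2^ne^{-k_n^4}$ this gives $|\kappa_n(x)|\leq k_n^{-2}+e^{-k_n^4/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:tal}]
We may assume that $F(u)=\Phi(u(y_1),\dots,u(y_m))$, where $\Phi$ is smooth and $\nabla\Phi$ is everywhere a probability vector. Indeed, replace $u$ by its interpolation through a fine partition of unity, and then mollify. Both operations preserve monotonicity and commutation with constants, and the approximations converge a.s.\ and in $L^1$.

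Let $\mu=\frac1N\sum_{i,l}\partial_l\Phi\big((g(y_{l'}+x_i))_{l'}\big)\,\delta_{y_l+x_i}$. This random probability measure is the gradient of $\bar F$. Realize the finitely many values of $g$ involved as the value at time $1$ of a Brownian motion $(g_\tau)$, and set $\mu_\tau=\E[\mu\,|\,g_\tau]$. By It\^o's formula, $\bar F-\E\bar F=\int_0^1\langle\mu_\tau,dg_\tau\rangle$. The bracket of this martingale is
\[
V=\int_0^1\iint\E[g(x)g(y)]\,d\mu_\tau(x)\,d\mu_\tau(y)\,d\tau\leq\eta+9\int_0^1\sum_S\mu_\tau(S)^2\,d\tau\,,
\]
where $S$ runs over a tiling of the plane by half-open squares of side $s$.

By stationarity, $\E\mu$ is the average of the translates by $x_1,\dots,x_N$ of a single probability measure. The squares $S-x_i$ are disjoint, so $\E\mu(S)\leq1/N$. Since $0\leq\mu(S)\leq1$, hypercontractivity (Lemma \ref{a:hyper}) gives $\E[\mu_\tau(S)^2]\leq(\E\mu(S))^{2/(1+\tau)}$. Hence for $\tau\leq1-\eta$,
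\[
\sum_S\E[\mu_\tau(S)^2]\leq N^{-(1-\tau)/(1+\tau)}\leq N^{-\eta/2}\,.
\]
For $\tau>1-\eta$ we use $\sum_S\mu_\tau(S)^2\leq1$. By Markov's inequality, $V\leq19\eta$ outside an event of probability at most $\eta^{-1}N^{-\eta/2}$. The exponential martingale inequality gives $\P[|\bar F-\E\bar F|>\eps,\ V\leq19\eta]\leq2e^{-\eps^2/(38\eta)}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:transfer}]
Write $k=k_n$. Let $s=2^ne^{-k^4}$ and $N=\lceil e^{k^3}\rceil$, and let $\eta$ be the maximum of $k^{-3/2}$ and $\sup_{|x|\geq s}|\kappa_n(x)|$. For large $n$ we have $2sN\leq|v|$, so we can place $N$ points on $[-v/2,v/2]$ at mutual distances at least $2s$. Apply Proposition \ref{p:tal} to $f_n$ and $F=T_{\calG+[-v/2,v/2]}$, and put $m=\E F(f_n)$. Since $k\eta\to0$ and $N^{-\eta/2}\leq e^{-k^{3/2}/2}$, for large $n$ we get
\[
\P\big[|\bar F-m|>\eps/2\big]\leq\delta_n^p\,.
\]
Moreover $T_\calG(f_n)\leq\bar F\leq T_{\calG+[-v,v]}(f_n)$. As $\calG$ is frequent, the first inequality forces $m>t-\eps/2$. The second then gives the result.
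\end{proof}

\subsection{Proofs of Lemmas \ref{l:directions} and \ref{l:rigid}}

\begin{proof}[Proof of Lemma \ref{l:directions}]
Call a rectangle frequent if the paths spanning it form a $(t,p)$-frequent family. Let $j\geq10$ and cut $Q(n,j,\theta)$ transversally into $64$ pieces of length $2^{n-5}$. A spanning path crosses one of them lengthwise. So if $Q(n,j,\theta)$ is frequent, the lengthwise crossings of a piece are $(t,p+1)$-frequent. Center this piece at $0$, and apply Lemma \ref{l:transfer} with $\eps=t/2$ and $v$ of length $2^{n-7}$ in direction $\theta$. This proves the first item.

Suppose that $Q(n,j,\theta)$ and $Q(n,j,\theta')$ are both frequent, with $j\geq10$. Apply the first item to $f_n$ in direction $\theta$ and to $-f_n$ in direction $\theta'$. With positive probability both crossings exist, and they are then disjoint. But if the angle between $\theta$ and $\theta'$ exceeds $C_02^{-j}$, with $C_0$ a large absolute constant, the two crossings traverse a common rhombus between different pairs of opposite sides, so they meet. Thus for every $j\geq0$ the frequent directions lie within $C_02^{-j}$ of one another. In the isotropic case we fix $J_n$ so that $C_02^{-J_n}<\pi/2$. By isotropy, no rectangle with $j=J_n$ is then frequent.

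Let $\calQ_n$ consist of the frequent $Q(n,j,\theta)$ with $j\leq J_n$ and $\theta\in\Theta_j$. It has at most $CJ_n$ elements. Let $\calQ_n'$ consist of the non-frequent $Q(n,i,\theta)$ with $i\leq J_n$ and $\theta\in\Theta_i$ such that either $i=0$, or $\theta$ is within $2^{-i}$ of the direction of some $Q(n,i-1,\theta')\in\calQ_n$. It also has at most $CJ_n$ elements. So outside an event of probability at most $CJ_n\delta_n^p$, no path of $\{f_n>t\}$ spans a rectangle of $\calQ_n'$.

In that case, let $\gamma\subset\{f_n>t\}$ have $Q_r(\gamma)=Q(n,j,\theta_j)$. By \eqref{e:fits} and induction on $i$, we have $Q(n,i,\theta_i)\in\calQ_n$ for all $i\leq\min(j,J_n)$. In the isotropic case this forces $j<J_n$. In the decay case, $|Q_r(\gamma)|\geq1$ gives $j\leq2n+2\leq J_n$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:rigid}]
Work in the coordinates of $Q$ and put $\eta=\delta_n^p$. Let $\alpha,\beta\subset[-1,1]^2$ have equal perimeters, let $\beta'$ be $\beta$ or $-\beta$, and suppose that $g=\tilde h_\alpha-\tilde h_{\beta'}$ has $\|g\|_\infty>\eta$.

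\textit{Step 1: four changes of sign.}
We use the Sturm-Hurwitz argument to show that, with $\xi=c\eta^4$, there are $u_1,\dots,u_4$ in cyclic order such that $(-1)^ig(u_i)>\xi$. As a function of the angle, $g$ is $C$-Lipschitz and orthogonal to $1$, $\cos$ and $\sin$. If the claim fails, then $\{g>\xi\}$ and $\{g<-\xi\}$ lie in complementary closed arcs. So some function $\varphi(x)=\cos(x-x_0)-\cos x_1$ is non-negative on the first set and non-positive on the second. Then
\[
0=\int g\varphi\geq\int|g||\varphi|-2\xi\int|\varphi|\,.
\]
We have $|g|\geq\eta/2$ on an arc of length $c\eta$. Since $|\varphi|$ is twice a product of two sines, its integral over that arc is at least $c\eta^3$. This is a contradiction if the constant in $\xi$ is small. By the Lipschitz bound, we may take the $u_i$ in a fixed grid of mesh $c\xi$ and still have $(-1)^ig(u_i)>\xi/2$.

\textit{Step 2: four changes of sign force an intersection.}
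Let $\alpha_1,\beta_1$ be paths such that $h_{\alpha_1}-h_{\beta_1}$ has strictly alternating signs at $u_1,\dots,u_4$, and suppose they are disjoint. Let $H$ be the convex hull of their union, and let $y_i\in\alpha_1\cup\beta_1$ maximize $\langle\cdot,u_i\rangle$. The $y_i$ belong alternately to the two paths. Every point of the ray $y_i+\R_+u_i$ has $y_i$ as its nearest point in $H$. So attaching these rays to the two paths keeps them disjoint. We obtain two disjoint curves which meet a large circle at interlaced points, which is impossible.

\textit{Step 3: the union bound.}
For each quadruple in the grid, sort the paths in $[-1,1]^2$ according to the four integers $\lfloor10h(u_i)/\xi\rfloor$. This gives at most $C\xi^{-8}\leq C\delta_n^{-32p}$ families in all. So with probability at least $1-\delta_n^p$, the set $\{f_n>t\}$ contains no member of $\calG$ or $-\calG$, for any of these families $\calG$ which is not $(t,34p)$-frequent.

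On this event, suppose that $\alpha,\beta\subset\{f_n>t\}$ are as above. The families $\calG\ni\alpha$ and $\calG'\ni\beta'$ attached to the quadruple of Step 1 are both frequent. Let $y=z(\alpha)-z(\beta')$ and $v=\xi e_1/10$. In the original coordinates $v$ has length $2^n\xi/10\geq\delta_n^{34p}2^n$. Apply Lemma \ref{l:transfer} with $\eps=t$ to $f_n$ and to an independent choice of sign, that is, to $f_n$ for $\calG$ and to $-f_n$ for $\calG'+y$. With positive probability, $f_n>0$ on some $\alpha_1\in\calG+[-v,v]$ and $f_n<0$ on some $\beta_1\in\calG'+y+[-v,v]$. In particular, such a disjoint pair exists. But $h_{\alpha_1}(u_i)-h_{\beta_1}(u_i)$ is within $4\xi/10$ of $g(u_i)$, which contradicts Step 2.
\end{proof}

\subsection{Proofs of Lemmas \ref{l:descent} and \ref{l:near}}

\begin{proof}[Proof of Lemma \ref{l:descent}]
Work in the coordinates of $Q$, so that $|K(\gamma)|\geq2^{-7}$. Let $\lambda=d(\gamma)$, $\nu=1-2\lambda\in[0,1]$ and $s=\sqrt\eta$. For a subpath $\alpha$ of $\gamma$, set
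\[
\tilde K(\alpha)=K(\alpha)-z(\alpha),\qquad\core(\alpha)=z(\alpha)+\nu\tilde K(\alpha),\qquad\phi(\alpha)=\operatorname{dist}(0,\core(\alpha))\,.
\]
Since $z(\alpha)\in K(\alpha)$, we have $\phi\leq2$. The support function of $\core(\alpha)$ is $h_\alpha-2\lambda\tilde h_\alpha$. Rigidity with $\beta=\alpha$ gives $|2\tilde h_\alpha-w_\alpha|\leq\eta$, so
\begin{equation}\label{e:core}
\big|h_{\core(\alpha)}-(h_\alpha-\lambda w_\alpha)\big|\leq\eta\,.
\end{equation}
In particular $\phi(\gamma)\leq\eta$.

We claim that every subpath $\alpha$ with $\per\alpha\geq s$ has a subpath $\beta$ with
\begin{equation}\label{e:step}
\per\beta=\per\alpha-s\qquad\text{and}\qquad\phi(\beta)^2\leq\phi(\alpha)^2+C\eta\,.
\end{equation}
Let $\mathcal B$ be the set of subpaths of $\alpha$ with perimeter $\per\alpha-s$. They cover $\alpha$, because the perimeter varies continuously as we grow a subpath from any point. Let $Y=\{z(\beta):\beta\in\mathcal B\}$, a compact set. For $\beta\in\mathcal B$, the function $h_\alpha-h_\beta$ is non-negative with integral $s$. So $|z(\alpha)-z(\beta)|\leq s/\pi$, and $\diam Y\leq s$.

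Fix $\beta_0\in\mathcal B$. By rigidity,
\[
h_\alpha=\max_{\beta\in\mathcal B}h_\beta=h_Y+\tilde h_{\beta_0}+O(\eta)\,.
\]
Taking Steiner points, $z(\alpha)$ is within $C\eta$ of the Steiner point of $\conv Y$, which belongs to $\conv Y$. As $\core(\alpha)=(1-\nu)z(\alpha)+\nu K(\alpha)$, it follows that
\[
\core(\alpha)\subset\conv Y+\nu\tilde K(\beta_0)+B(C\eta)\,.
\]
So there are $a\in\nu\tilde K(\beta_0)$ and a convex combination $y=\sum\pi_iy_i$ of points of $Y$ with $|y+a|\leq\phi(\alpha)+C\eta$. As in the Shapley-Folkman-Starr theorem \cite{st}, passing from $\conv Y$ to $Y$ costs only a second order term:
\[
\sum\pi_i|y_i+a|^2=|y+a|^2+\sum\pi_i|y_i-y|^2\leq(\phi(\alpha)+C\eta)^2+\eta\,.
\]
Hence some $\beta\in\mathcal B$ has $|z(\beta)+a|^2\leq\phi(\alpha)^2+C\eta$. By rigidity, $a$ is within $\eta$ of $\nu\tilde K(\beta)$. This proves \eqref{e:step}.

Iterate \eqref{e:step} starting from $\gamma$, and let $\gamma'$ be the first subpath obtained whose hull has area at most $|K(\gamma)|/2$. Until then the perimeter exceeds an absolute constant, so the iteration can proceed. Since $\per\gamma\leq8$, it takes at most $8/s$ steps. Thus $\phi(\gamma')\leq C\eta^{1/4}$.

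At each step $h_\alpha-h_\beta$ is non-negative and $C$-Lipschitz with integral $s$, so it is at most $C\sqrt s$. The area therefore drops by at most $C\sqrt s$ per step. For $\eta_0$ small this gives $|K(\gamma')|\geq|K(\gamma)|/3$, and then $\wid\gamma'\geq c$ by \eqref{e:area}. By \eqref{e:core},
\[
h_{\gamma'}-\lambda w_{\gamma'}\geq-\phi(\gamma')-\eta\geq-C\eta^{1/4}w_{\gamma'}\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:near}]
Apply Lemma \ref{l:directions} at level $t/2$ with $p=1$, and Lemma \ref{l:rigid} at level $t/2$ with $p=4$ to each rectangle of $\calQ_n$. By \eqref{e:sum}, the Borel-Cantelli lemma and Lemma \ref{l:approx}, a.s.\ there is $n_1\geq1$ with the following property. If $\gamma\subset\{f>t\}$ has $0\in K(\gamma)$ and $|K(\gamma)|\geq4^{n_1}$, then its scale $n$ is at least $n_1$, the rectangle $Q_0(\gamma)$ is in $\calQ_n$, and $\{f>t\}$ is $\delta_n^4$-rigid in $Q_0(\gamma)$. Increasing $n_1$, we may assume that $\delta_n^4\leq\eta_0$ for $n\geq n_1$, and that $C\sum_{n\geq n_1}(J_n+10)\delta_n<\lambda$, with $C$ as in Lemma \ref{l:descent}.

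Let $\gamma\subset\{f>t\}$ have depth at least $\lambda$. While the area of the hull is at least $4^{n_1}$, replace $\gamma$ by the subpath given by Lemma \ref{l:descent} in $Q_0(\gamma)$, which $\gamma$ fills by \eqref{e:fits}. A step at scale $n$ costs at most $C\delta_n$ in depth. There are at most $J_n+10$ such steps, since each at least halves an area lying in $[2^{2n-J_n-7},2^{2n+2}]$. So the depth stays positive.

We end with a subpath $\gamma'$ such that $0\in K(\gamma')$ and, by \eqref{e:area}, $\wid\gamma'\leq2^{n_1+1}$. Let $u$ realize this width. Since $\gamma'$ is connected and $0\in K(\gamma')$, the path meets the line $\R u$. It does so within distance $\wid\gamma'$ of $0$. Take $\rho=2^{n_1+1}$.
\end{proof}

\section{Proofs of Proposition \ref{p:hull} and of Theorems \ref{t:main} and \ref{t:cross}}\label{s:perco}

\subsection{The phase transition}

\begin{proof}[Proof of Proposition \ref{p:hull}]
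Apply Lemma \ref{l:directions} and Theorem \ref{t:key} at level $t/2$ with $p=1$. By \eqref{e:fits}, the probability that $\{f_n>t/2\}$ contains a path of scale $n$ with $0\in K(\gamma)$ and $|K(\gamma)|\geq1$ is at most $CJ_n\delta_n$. We conclude by \eqref{e:sum}, the Borel-Cantelli lemma and Lemma \ref{l:approx}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
A.s.\ the conclusion of Proposition \ref{p:hull} holds for all rational $t>0$, for both $f$ and $-f$, and with $0$ replaced by any rational point.

An unbounded component of the open set $\{f>t\}$ would contain a small circle around a rational point, together with paths from this circle to arbitrarily distant points. The resulting hulls would have unbounded area. So all components of $\{f>t\}$ and of $\{f<-t\}$ are bounded, for every $t>0$. This settles the case $\ell<0$.

Let $\ell>0$. For $r$ large, no loop in $\{f<-\ell/2\}$ surrounds $B(r)$. By Lemma \ref{a:plane}, for every $R>r$ the set $\{f>-3\ell/4\}$ contains a path from $\partial B(r)$ to $\partial B(R)$. The compact set $\partial B(r)\cap\{f\geq-3\ell/4\}$ is covered by finitely many components of $\{f>-\ell\}$, so one of them is unbounded.

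Suppose that $x$ and $y$ lie in distinct unbounded components of $\calD_\ell$. The compact set $[x,y]\cap\{f\leq-\ell\}$ is covered by finitely many components of $\{f<-\ell/2\}$. Choose $R$ so that $B(R-1)$ contains these components and $[x,y]$. By Lemma \ref{a:plane}, some Jordan curve disjoint from $\calD_\ell\cap B(R)$ separates $x$ from $y$. This curve meets $[x,y]$. It cannot lie in $B(R)$, since it would then enclose an unbounded component of $\calD_\ell$. So it contains a path in $\{f<-\ell\}$ from $[x,y]$ to $\partial B(R)$, contrary to the choice of $R$.
\end{proof}

\subsection{Crossing probabilities}

Proposition \ref{p:hull} does not by itself exclude that a large box contains a few long, very flat paths. We use the faster decay to rule these out.

\begin{proof}[Proof of Theorem \ref{t:cross}]
We are in the decay case, so $f_n=f$ and $\delta_n\leq n^{-3}$. Let $t>0$. We first prove that
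\begin{equation}\label{e:box}
\P\big[\{f>t\}\cap[-R,R]^2\text{ contains a path of diameter at least }R/2\big]\xrightarrow[R\to\infty]{}0\,.
\end{equation}
Let $\Lambda=(\log R)^{10}$. A crossing of an $a\times w$ rectangle, in any position, is a path in it which joins its two sides of length $w$. Call the crossing \emph{thick} if $\max(1,\wid\gamma)\geq w/\Lambda$.

\textit{Step 1: thick crossings are unlikely.}
Let $P$ be an $a\times w$ rectangle with $\sqrt R\leq a\leq R$ and $1\leq w\leq a\Lambda$. Let $T_P$ be the threshold of its thick crossings, evaluated at $f$. We claim that $\P[T_P>t/2]\to0$, uniformly in $P$.

Put $r=\max(1,w/\Lambda)$. Every crossing meets one of at most $\Lambda+1$ fixed discs of radius $r$ centered on a side of $P$. By stationarity, consider the disc $B(r)$. The scale $n$ of a crossing takes $O(\log R)$ values, all of order $\log R$. By Lemma \ref{l:directions} with $p=5$, we may assume that $Q_r(\gamma)\in\calQ_n$, at a cost $Cn\delta_n^5$ for each $n$.

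If $\wid\gamma\geq r$, then $\gamma$ fills $Q_r(\gamma)$. This has probability at most $\delta_n^5$ for each rectangle, by Theorem \ref{t:key}. Otherwise, thickness gives $r=1$, and $\gamma$ spans a rectangle with $2^{n-j}\leq8$. This too has probability at most $\delta_n^5$ for large $n$. If not, the first item of Lemma \ref{l:directions} would connect $B(8)$ to distance $2^{n-7}$ in $\{f>t/4\}$ with probability at least $3/4$. For large $n$ this contradicts Theorem \ref{t:main}, since $B(8)\cap\{f\geq t/4\}$ is covered by finitely many bounded components of $\{f>t/8\}$.

In total $\P[T_P>t/2]\leq C\Lambda(\log R)^{2-15}\to0$. By Lemma \ref{a:conc}, $T_P$ has variance at most $C$. Hence $\|(T_P-t/2)_+\|_2\leq C$, and Cauchy-Schwarz gives $\E T_P\leq3t/4$ for large $R$.

\textit{Step 2: a long path has many thick pieces.}
By the decay assumption we can choose an integer $k=k(R)\leq(\log R)^2$ with $k/\log R\to\infty$ and $k\sup_{|x|\geq\sqrt R}|\kappa(x)|\leq1$. Define
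\[
a_0=R/10,\quad w_0=30R,\quad a_{i+1}=a_i/(10k),\quad w_{i+1}=10w_i/\Lambda\,,
\]
up to the first index $i_*$ with $w_{i_*}\leq\Lambda$. Then $(10k)^{i_*+1}\leq R^{1/5+o(1)}$. So for large $R$ and all $i\leq i_*$, we have $a_i/(2k)\geq\sqrt R$ and $10\leq w_i\leq300a_i$.

Let $\mathcal P_i$ be the set of $a_i\times w_i$ rectangles with center in $\Z^2\cap B(10R)$ and direction in $R^{-2}\Z\cap[0,\pi)$. There are at most $R^5$ rectangles in all. A path in $[-R,R]^2$ with diameter at least $5a_i$ and width at most $w_i/10$ contains a crossing of a member of $\mathcal P_i$. Cut each member of $\mathcal P_i$ into $2k$ pieces of size $(a_i/2k)\times w_i$, and keep every other piece.

A path as in \eqref{e:box} contains a crossing of a member of $\mathcal P_0$. Suppose it contains a crossing of $P\in\mathcal P_i$. Then it crosses each kept piece of $P$. If one of these crossings is not thick, then $i<i_*$, and this crossing has diameter at least $5a_{i+1}$ and width less than $w_{i+1}/10$. So it contains a crossing of a member of $\mathcal P_{i+1}$. Continuing, we find a rectangle all of whose kept pieces $P_1,\dots,P_k$ have thick crossings in $\{f>t\}$.

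These pieces are at mutual distances at least $\sqrt R$, and Step 1 applies to them. By Lemma \ref{a:conc} with $V\leq2k$, for a given rectangle,
\[
\P\Big[\sum_{m=1}^kT_{P_m}>kt\Big]\leq e^{-t^2k/64}\,.
\]
Since $k/\log R\to\infty$, a union bound proves \eqref{e:box}.

If $\Cross_\ell(R)$ fails, Lemma \ref{a:plane} gives a path of diameter at least $4R$ in $\{-f>\ell/2\}\cap[0,6R]^2$. So the first assertion follows from \eqref{e:box}.

\textit{Step 3: exponential decay.}
Assume (Strong) Condition \ref{c:decay} and let $t=\ell/2$. For $L\geq1$ and $y\in\Z^2$, let $T_y$ be the threshold, evaluated at $-f$, of the paths in $Ly+[-L,L]^2$ of diameter at least $L/2$. As in Step 1, \eqref{e:box} implies that $\E(T_y)_+\to0$ as $L\to\infty$. Given an integer $M$, fix $L$ such that $(2M+1)^2\E(T_y)_+\leq t/2$.

Let $N=M\lfloor R/(ML)\rfloor$ with $R$ large. If $\Cross_\ell(R)$ fails, the cells $Ly+[-L/2,L/2]^2$ visited by the dual path contain a chain of distinct sites $y_1,\dots,y_N$ with $|y_{i+1}-y_i|_\infty=1$ and $T_{y_i}>t$ for all $i$. The skeleton $(y_1,y_{M+1},y_{2M+1},\dots)$ takes at most $CR^2(2M+1)^{2N/M}$ values.

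For a given skeleton, let $\Psi$ be the maximum of $\sum_iT_{y_i}$ over the chains having that skeleton. Then $\E\Psi\leq Nt/2$. Since $\beta>2$, Lemma \ref{a:conc} applies with $V\leq C_\kappa N$, where $C_\kappa$ depends on neither $L$ nor $M$. Therefore
\[
1-\P[\Cross_\ell(R)]\leq CR^2(2M+1)^{2N/M}e^{-t^2N/(8C_\kappa)}\,.
\]
Taking $M$ large proves the bound for large $R$. For bounded $R$ it suffices to decrease $c$: the function $0$ is in the support of the law of $f$, so $f>-\ell$ on any given compact set with positive probability.
\end{proof}

\section{Proof of Theorem \ref{t:counter}}\label{s:counter}

The example is a sum of independent layers of small variance. Within one layer, lacunary frequencies give the same variance many nearly independent chances, at different scales, to produce a deep circuit around the origin.

\subsection{One layer}

\begin{lemma}\label{l:layer}
For all large $M$ there are a number $D=D(M)$, with $D\to\infty$ and $\log\log\log D\leq CM^2$, and a smooth, $D_4$-symmetric, stationary centered Gaussian field $F$, such that:
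\begin{enumerate}
\item $F$ has variance $4$, its covariance vanishes for $|x|\geq D^2$, and the variance of each of its derivatives is bounded uniformly in $M$.
\item With probability tending to one as $M\to\infty$, there is a rectangle $\mathcal R$ with $[-2,2]^2\subset\mathcal R\subset[-D,D]^2$ such that $F\leq-M$ on the $1$-neighborhood of $\partial\mathcal R$.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1: many nearly independent trials.}
Let $\psi(\theta)=\operatorname{Re}(\zeta_1e^{i\theta}+\zeta_2e^{2i\theta})$, where the real and imaginary parts of $\zeta_1,\zeta_2$ are independent standard normals. Let $\mathfrak m=\E\max\psi$ and
\[
Z(\psi)=(\max\psi-\mathfrak m,\ -\min\psi-\mathfrak m)\in\R^2\,.
\]
The coordinates of $Z$ are centered and exchangeable. Their sum is not constant. Neither is their difference, as $\cos\theta+\cos2\theta$ shows. So the covariance matrix $\Sigma$ of $Z$ is invertible. Also, $Z$ is invariant under shifts of $\theta$, which rotate $\zeta_1$ and $\zeta_2$. So $Z$ is orthogonal to all linear functions of $\psi$.

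Consider the convex set
\[
\mathcal O=\{(y,y')\in\R^2\times\R^2:\ y_2\geq y_1'+M+1,\ y_2'\geq y_1+M+1\}\,,
\]
and let $p$ be its measure under $\mathcal N(0,\Sigma)^{\otimes2}$. Then $p\to0$ and $p\geq e^{-CM^2}$. Set $m=\lceil p^{-2}\rceil$, $b=m^4$ and $n=b^m$.

Put independent copies $\psi_w$ of $\psi$ on the $n$ leaves of the $b$-ary tree of height $m$. For a vertex $v$ of generation $|v|=i$, let $\psi_v$ be $b^{-(m-i)/2}$ times the sum of the $\psi_w$ over the leaves descending from $v$. Within a generation, these are independent copies of $\psi$. Define
\[
S_i=b^{-i/2}\sum_{|v|=i}Z(\psi_v)\qquad(1\leq i\leq m)\,.
\]
Let $S_i'$ come from an independent copy of the whole construction, and let $E_i=\{(S_i,S_i')\in\mathcal O\}$.

For $i<l$, grouping terms by their ancestor in generation $i$ writes $(S_i,S_l,S_i',S_l')$ as a normalized sum of $b^i\geq b$ i.i.d.\ vectors with bounded third moments. If $v'$ is a descendant of $v$ at distance $d$, then $\psi_v$ and $\psi_{v'}$ have correlation $b^{-d/2}$. By Lemma \ref{a:hyper}, the covariances between $Z(\psi_v)$ and $Z(\psi_{v'})$ are $O(b^{-d})$. So those between $S_i$ and $S_l$ are $O(b^{-(l-i)/2})$. Lemma \ref{a:be} now gives
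\[
\P[E_i]=p+O(b^{-1/2}),\qquad\P[E_i\cap E_l]=p^2+O(b^{-1/2})\,.
\]
As $b^{-1/2}=m^{-2}$, the number of $i$ for which $E_i$ occurs has mean $(1+o(1))mp$ and variance $O(mp)$. Since $mp\to\infty$, some $E_i$ occurs with probability tending to one.

\textit{Step 2: each trial takes place at its own scale.}
Number the non-root vertices $\iota(v)=1,2,\dots$ generation by generation. Let $N_i\leq2n$ be the number of them in generations $1,\dots,i$. Set $\Lambda=n^2$ and $\eps_v=\Lambda^{-\iota(v)}$. Let $\Omega_v$ be the sum of the $\eps_{v'}$ over the non-root ancestors $v'$ of $v$, including $v$. Define the stationary process
\[
g(x)=n^{-1/2}\sum_{w\text{ leaf}}\psi_w(\Omega_wx),\qquad x\in\R\,.
\]
With probability tending to one, $\sum_w\|\psi_w'\|_\infty\leq n^{5/4}$. In that case $\|g'\|_\infty=o(1)$, and changing all the phases by $O(m/\Lambda)$ changes the sum by $o(1)$.

Fix $i$. If $w$ descends from $v$ with $|v|=i$, then $|\Omega_w-\Omega_v|\leq2\Lambda^{-N_i-1}$. So for $|x|\leq11\Lambda^{N_i}$,
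\begin{equation}\label{e:up}
g(x)=b^{-i/2}\sum_{|v|=i}\psi_v(\Omega_vx)+o(1)\leq b^{i/2}\mathfrak m+S_{i,1}+o(1)\,.
\end{equation}

We can prescribe all the phases $\eps_vx$ modulo $2\pi$, for $|v|\leq i$, up to $O(1/\Lambda)$, by a point $x\in[\Lambda^{N_i},10\Lambda^{N_i}]$. To do so, first match the phase of index $N_i$ with a point of $[2\Lambda^{N_i},9\Lambda^{N_i}]$. Then, for $\iota=N_i-1,\dots,1$ in turn, match the phase of index $\iota$ by moving $x$ by at most $\pi\Lambda^\iota$. The later moves disturb each phase by at most $2\pi/\Lambda$. The same works for negative $x$.

Prescribe the phase $0$ if $|v|<i$, and a minimum point of $\psi_v$ if $|v|=i$. We get points $x^\pm$ with $\pm x^\pm\in[\Lambda^{N_i},10\Lambda^{N_i}]$ such that
\begin{equation}\label{e:down}
g(x)\leq-b^{i/2}\mathfrak m-S_{i,2}+o(1)\qquad\text{for }|x-x^\pm|\leq1\,.
\end{equation}
Let $\tilde g$ and $\tilde x^\pm$ come from the independent copy, and let $F_0(x_1,x_2)=g(x_1)+\tilde g(x_2)$. On $E_i$, \eqref{e:up} and \eqref{e:down} give $F_0\leq-M-1+o(1)$ on the $1$-neighborhood of the boundary of $[x^-,x^+]\times[\tilde x^-,\tilde x^+]$. Take $D=11\Lambda^{N_m}$. Then $\log D\leq Cn\log n$ and $\log n=4m\log m$, so $\log\log\log D\leq CM^2$.

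\textit{Step 3: cutting off the correlations.}
Let $X$ be a smooth stationary Gaussian field of variance $1$, whose covariance $\chi$ is radial and supported in $B(1)$. Define $F$ by replacing each of the real standard normals in $F_0$ by an independent copy of $X(x/D^2)$. We couple the two fields by using the values $X(0)$ in $F_0$. The covariance of $F$ is that of $F_0$ multiplied by $\chi(x/D^2)$, so it is $D_4$-symmetric. All frequencies of $F_0$ are at most $1$, so the first item holds. The expected supremum of $|F-F_0|$ on $[-2D,2D]^2$ is $O(\sqrt n/D)=o(1)$, which gives the second item.
\end{proof}

\subsection{The conclusion}

\begin{proof}[Proof of Theorem \ref{t:counter}]
We define $f=\sum_{k\geq1}a_kF_k(\cdot/L_k)$, where the $F_k$ are independent fields given by Lemma \ref{l:layer} with parameters $M_k$ and $D_k$. Write $f_{<k}$ and $f_{>k}$ for the sums of the earlier and of the later layers.

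Let $r_0=1$ and $a_0=1/2$. Suppose that $f_{<k}$ has been defined, and that its covariance vanishes at distances at least $r_{k-1}$. Choose $u_k\geq0$ such that the supremum of $f_{<k}$ on a square of side $r_{k-1}$ exceeds $u_k$ with probability at most $16^{-4}$. For $a_k\leq a_{k-1}/2$, to be chosen small, set
\[
M_k=(u_k+k+1)/a_k,\qquad L_k=r_{k-1}D_k,\qquad r_k=L_kD_k^2\,.
\]
By the first item of Lemma \ref{l:layer}, $f$ is smooth and $D_4$-symmetric. Each layer has a compactly supported covariance, so $f$ has a spectral density.

\textit{Decay.} For $r_{k-1}\leq|x|\leq r_k$ we have $|\kappa(x)|\leq4\sum_{j\geq k}a_j^2\leq6a_k^2$. For small $a_k$ we have $D_k\geq r_{k-1}$, and so $6a_k^2\log\log\log r_k\leq C_k$, with $C_k$ independent of $a_k$. Choose $x_k\geq100$ such that $\omega\geq C_k$ on $[x_k,\infty)$. Then take $a_k$ so small that also $6a_k^2\log\log\log x_k\leq1$. The stated bound on $\kappa$ follows.

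\textit{Absence of percolation.} The following three events have probability tending to one as $k\to\infty$.
\begin{itemize}
\item The second item of Lemma \ref{l:layer} holds for $F_k$, with some rectangle $\mathcal R$.
\item We have $|f_{>k}|\leq1$ on $B(r_k)$. Indeed $L_j\geq r_k$ for $j>k$, so the expected supremum is at most $C\sum_{j>k}a_j$.
\item The set $\{f_{<k}>u_k\}\cap B(r_k)$ contains no path of diameter at least $L_k$. Indeed, such a path meets a chain of $\lfloor D_k/3\rfloor$ distinct, successively adjacent grid squares of side $r_{k-1}$. The restrictions of $f_{<k}$ to at least a quarter of these squares are independent. So the probability is at most $CD_k^6(8/16)^{D_k/3}$.
\end{itemize}
When all three hold, $f\leq f_{<k}-u_k-k$ on the $L_k$-neighborhood of $L_k\partial\mathcal R$. So no path in $\{f>-k\}$ joins $B(L_k)$ to the complement of $B(r_k)$. A.s.\ this happens for infinitely many $k$. An unbounded component of any $\calD_\ell$ would lie in a component of the open set $\{f>-k\}$ for all $k>\ell$, and would provide such a path for all large $k$.
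\end{proof}

\appendix

\section{Classical results used in the proofs}\label{s:app}

\begin{lemma}[Gaussian concentration, see \cite{le}]\label{a:conc}
Let $F_1,\dots,F_k$ be threshold functionals depending on compact sets $A_1,\dots,A_k$, and let $\mathcal I$ be a collection of subsets of $\{1,\dots,k\}$. Set
\[
\Psi=\max_{I\in\mathcal I}\sum_{m\in I}F_m(f),\qquad V=\max_{I\in\mathcal I}\sum_{m,m'\in I}\ \sup_{x\in A_m,\,y\in A_{m'}}|\kappa(x-y)|\,.
\]
Then $\P[\pm(\Psi-\E\Psi)>\lambda]\leq e^{-\lambda^2/(2V)}$ for all $\lambda>0$.
\end{lemma}

This is the concentration inequality for Lipschitz functions. Indeed, if $h$ has unit norm in the Cameron-Martin space, then $\sum_{m\in I}\sup_{A_m}|h|\leq\sqrt V$.

\begin{lemma}[see \cite{ja}]\label{a:hyper}
Let $X,X'$ be jointly Gaussian centered vectors, each with covariance $\Sigma$, and with cross-covariance $\sqrt\tau\,\Sigma$, where $\tau\in[0,1]$. Then $\|\E[\varphi(X')\,|\,X]\|_2\leq\|\varphi(X')\|_{1+\tau}$. If $\varphi(X')$ is centered and orthogonal to all linear functions of $X'$, then $\|\E[\varphi(X')\,|\,X]\|_2\leq\tau\|\varphi(X')\|_2$.
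\end{lemma}

\begin{lemma}[Berry-Esseen bound for convex sets, see \cite{be}]\label{a:be}
Let $X_1,\dots,X_N$ be i.i.d.\ centered vectors in $\R^d$ with identity covariance, and let $G$ be a standard Gaussian vector. For every convex Borel set $A$,
\[
\Big|\P\Big[N^{-1/2}\sum X_i\in A\Big]-\P[G\in A]\Big|\leq C_d\,N^{-1/2}\,\E|X_1|^3\,.
\]
\end{lemma}

\begin{lemma}[Plane topology]\label{a:plane}
Let $u$ be continuous and let $a<b$.
\begin{enumerate}
\item In a rectangle, $\{u>a\}$ contains a left-right path or $\{u<b\}$ contains a top-bottom path. In an annulus, $\{u>a\}$ contains a path joining the two boundary circles or $\{u<b\}$ contains a loop separating them.
\item Two distinct components of a compact subset of the plane are separated by a Jordan curve disjoint from that set.
\end{enumerate}
\end{lemma}

The first item is duality for site percolation on a fine triangulation, with vertices colored according to the sign of $u-(a+b)/2$. The second is Zoretti's theorem, see \cite{wh}. For the basic properties of support functions, and the fact that a convex body contains its Steiner point, see \cite{sc}.

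\end{document}
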